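\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\wM}{\widetilde M}
\newcommand{\hC}{\widehat C}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
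\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Pollicott--Ruelle resonances for pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Laplace transforms of correlations of smooth pseudo-Anosov flows
continue meromorphically to the complex plane. By a theorem of Faure,
Gou\"ezel and Lanneau, this was known for suspensions of linear pseudo-Anosov
maps and observables supported away from the singularities. We remove both
restrictions.

For observables which behave like a power of the distance to the singular
orbits, every pole is a resonance of the flow or belongs to an explicit lattice
attached to a singular orbit. This gives a complete asymptotic expansion of
correlations for non-linear pseudo-Anosov maps. For a linear pseudo-Anosov map
of a translation surface which fixes the separatrices, we find all resonances
of smooth observables. Besides the cohomological ones, they include an explicit
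sequence of rational powers of the dilatation.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed three-manifold and let $\varphi=(\varphi_t)_{t\in\R}$ be a
\emph{smooth pseudo-Anosov flow} on $M$. Such a flow is $C^\infty$ and
uniformly hyperbolic on the complement $M^\circ$ of a finite union $\Sigma$ of
periodic orbits. Along these orbits its stable and unstable foliations branch
into several prongs (see Definition~\ref{def:pA}). Basic examples are
suspensions of pseudo-Anosov maps and covers of Anosov flows branched over
periodic orbits. For a volume $\nu$ and observables $f,g$ we study the Laplace
transform of their correlation,
\begin{equation}\label{eq:laplace}
\hC_{f,g}(s)=\int_0^\infty e^{-st}\int_M f\cdot (g\circ\varphi_t)\,d\nu\,dt,
\end{equation}
which is holomorphic when $\re s$ is large. If it continues meromorphically,
its poles are called \emph{Pollicott--Ruelle resonances}.

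For Axiom A flows, continuation to a strip goes back to Pollicott \cite{Po} and
Ruelle \cite{Ru}. Continuation to the whole plane was proved for $C^\infty$
Anosov flows by Butterley and Liverani \cite{BL} and by Faure and Sj\"ostrand
\cite{FS}, and for open hyperbolic systems by Dyatlov and Guillarmou \cite{DG}.
In these works the flow is smooth near the whole hyperbolic set.

In the presence of prongs, the main result is due to Faure, Gou\"ezel and
Lanneau \cite{FGL}, who computed the resonances of linear pseudo-Anosov maps.
We recall the orientable case. Let $\phi$ be an affine map of a translation
surface $S$ with derivative $\diag(\lambda,\lambda^{-1})$, $\lambda>1$, and let
$\Xi$ be the set of eigenvalues of $\phi^*$ on $H^1(S)$ other than
$\lambda^{\pm1}$. For smooth $f,g$ supported away from the cone points and every
$\varepsilon>0$,
\begin{equation}\label{eq:expansion}
C_n(f,g):=\int_S f\cdot (g\circ\phi^n)\,d\nu
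=\sum_{|\omega|\geq\varepsilon}P_\omega(n)\,\omega^n+O(\varepsilon^n),
\end{equation}
where the sum is finite and the $P_\omega$ are polynomials. The numbers
$\omega$ which occur for some such $f,g$ form the set
\begin{equation}\label{eq:FGL}
\cR_c(\phi)=\{1\}\cup\{\lambda^{-n}\xi:\ \xi\in\Xi,\ n\geq1\}.
\end{equation}
Forni \cite{Fo} approached these resonances through cohomological equations,
and abelian covers are treated in \cite{ACRT}. For transitive smooth
pseudo-Anosov flows, J\'ez\'equel and Zung \cite{JZ} proved that the twisted
Ruelle zeta function is meromorphic on $\C$. They count periodic orbits with a
Markov partition, and so avoid constructing a function space adapted to the
flow, which they describe as a difficult task.

These results leave two questions. Does \eqref{eq:laplace} continue to $\C$ for
a general pseudo-Anosov flow, or even for the suspension of a non-linear map?
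And what happens, already for linear maps, if the observables do not vanish
near the singularities? In this paper we answer both.

Let $\wM$ be the manifold with boundary obtained by introducing polar
coordinates around $\Sigma$, and let $\rho$ be a boundary defining function on
$\wM$. We take $\nu$ to be $\rho$ times a smooth positive density on $\wM$, as
is the case for the flat volume. For $a\in\C$ with $\re a>-1$ put
\[
\cO_a=\rho^a\,C^\infty(\wM)\subset L^2(\nu).
\]
A singular orbit $\gamma\subset\Sigma$ has Lyapunov exponents
$\alpha_\gamma>0>-\beta_\gamma$. Let $T_\gamma$ be the least period of $\gamma$
after which every prong returns to itself. We define
\begin{align*}
\Lambda^s_\gamma(a)&=\{-(k+1)(\alpha_\gamma+\beta_\gamma)-(a+l)\beta_\gamma:\
k,l\in\Z_{\geq0}\}+\tfrac{2\pi i}{T_\gamma}\Z,\\
\Lambda^u_\gamma(b)&=\{-k(\alpha_\gamma+\beta_\gamma)-(b+l+2)\alpha_\gamma:\
k,l\in\Z_{\geq0}\}+\tfrac{2\pi i}{T_\gamma}\Z.
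\end{align*}

\begin{theorem}\label{thm:main}
Let $\varphi$ be a smooth pseudo-Anosov flow.
\begin{itemize}
\item[(i)] For $f,g\in C_c^\infty(M^\circ)$ the function $\hC_{f,g}$ continues
meromorphically to $\C$. The set $\Res(\varphi)$ of all poles of these functions
has no accumulation point. At each of its points the order of the pole is
bounded independently of $f,g$, and the coefficients of the polar part are
bilinear forms of finite rank.
\item[(ii)] Let $\re a,\re b>-1$, $f\in\cO_b$ and $g\in\cO_a$. Then $\hC_{f,g}$
continues meromorphically to $\C$, and its poles lie in
\[
\Res(\varphi)\cup\bigcup_{\gamma\subset\Sigma}
\big(\Lambda^s_\gamma(a)\cup\Lambda^u_\gamma(b)\big).
\]
\end{itemize}
\end{theorem}

The flow need not be transitive, volume preserving, or linearizable near
$\Sigma$. We do not bound $\hC_{f,g}$ for large $|\operatorname{Im}s|$, so the
theorem gives no rate of mixing for flows. For maps no such bound is needed.
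Call a homeomorphism $\phi$ of a closed surface $S$ a \emph{smooth
pseudo-Anosov map} if its suspension with roof $1$ is a smooth pseudo-Anosov
flow, with pronged sections in the fibre. The classes $\cO_a$ and the area $\nu$
are defined on $S$ as above.

\begin{corollary}\label{cor:maps}
Let $\phi$ be a smooth pseudo-Anosov map, $f\in\cO_b$ and $g\in\cO_a$. Then
\eqref{eq:expansion} holds for every $\varepsilon>0$. Every $\omega$ which occurs
either belongs to the set $\cR_c(\phi)$ of those occurring for smooth observables
supported away from the singularities, or equals $e^s$ with $s$ in some
$\Lambda^s_\gamma(a)\cup\Lambda^u_\gamma(b)$.
\end{corollary}

The local lattices cannot be omitted, even for smooth observables. A translation
surface is a Riemann surface, with local coordinate $w=z^{1/m_\sigma}$ at a cone
point $\sigma$ of angle $2\pi m_\sigma$, so $C^\infty(S)$ is well defined. The
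hypothesis of the next theorem always holds for some iterate.

\begin{theorem}\label{thm:linear}
Let $\phi$ be an affine map of a translation surface $S$ with derivative
$\diag(\lambda,\lambda^{-1})$, $\lambda>1$, which fixes every cone point and every
separatrix. Then \eqref{eq:expansion} holds for all $f,g\in C^\infty(S)$. The set
of $\omega$ which occur for some $f,g\in C^\infty(S)$ is exactly
\[
\cR=\cR_c(\phi)\cup\bigcup_\sigma
\Big\{\lambda^{-2-\frac{j+j'}{m_\sigma}}:\ j,j'\geq1,\
m_\sigma\nmid j,\ m_\sigma\nmid j'\Big\},
\]
where $\cR_c(\phi)$ is given by \eqref{eq:FGL}.
\end{theorem}

For example, in genus two with one cone point the second set is
$\{\lambda^{-8/3},\lambda^{-3},\lambda^{-10/3},\dots\}$.

\subsection{Methods and outline}
As in \cite{Rugh,JZ}, we replace the flow by finitely many hyperbolic maps
between pieces of the plane. Their transfer operator acts on a variant of the
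spaces of Baladi and Tsujii \cite{BT}, and we estimate it microlocally as in
\cite{FRS}. To deal with a singular orbit we cut a transverse disc along the
unstable prongs only. Each piece is a smooth half-plane, which we extend to a
plane. No orbit of the flow enters the added halves, so they do not affect
correlations. This already proves Theorem~\ref{thm:main}(i).

An observable in $\cO_a$ is in general singular in every direction, so it lies
in none of the high-order anisotropic spaces. We correct it by a local
coboundary, after which its singular part is supported in a thin cone around the
stable prongs. After a blow-up, this cone is a neighbourhood of a new hyperbolic
fixed point, and $\rho^a$ turns into a smooth weight. The spectrum of this fixed
point is $\Lambda^s_\gamma(a)$. The other observable is moved in the same way to
a thin cone around the unstable prongs.

Both the cutting and the correction create artificial poles. We remove them by
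letting $a$ and $b$ vary. All poles lie on hyperplanes in the space of $(s,a,b)$,
and each artificial hyperplane reaches a region where the function is known to
have no pole.

\subsection{Structure of the paper}
Definitions are collected in \S\ref{sec:prelim}, and the function spaces are
studied in \S\ref{sec:operators}. In \S\ref{sec:sections} we construct the
sections and prove Theorem~\ref{thm:main}(i). The correction is carried out in
\S\ref{sec:correction}. Theorem~\ref{thm:main}(ii) and Corollary~\ref{cor:maps}
are proved in \S\ref{sec:proof}, and Theorem~\ref{thm:linear} in
\S\ref{sec:linear}.

\section{Preliminary material}\label{sec:prelim}
This section fixes the class of flows and recalls two facts about meromorphic
families. Points of $\R^2$ are written $z=(x,y)$.

\subsection{Smooth pseudo-Anosov flows}
We use the local model of \cite{JZ}. A \emph{pronged section} is an open
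topological disc $D\subset M$, with a marked point $o$ called its vertex, such
that $(z,t)\mapsto\varphi_t(z)$ maps $D\times(-\epsilon,\epsilon)$
homeomorphically onto an open set. It is divided into $2p\geq4$ closed quadrants
by arcs issuing from $o$, alternately called stable and unstable prongs. Each
union of two adjacent quadrants, called a \emph{half-disc}, has a chart onto a
neighbourhood of $0$ in a closed half-plane. This chart sends $o$ to $0$,
unstable prongs into the $x$-axis and stable prongs into the $y$-axis. On each
closed quadrant the two charts differ by a $C^\infty$ diffeomorphism.

\begin{definition}\label{def:pA}
A continuous flow $\varphi$ on $M$ without fixed points is a \emph{smooth
pseudo-Anosov flow} if there is a finite union $\Sigma$ of periodic orbits with
the following properties.
\begin{itemize}
\item[(a)] On $M^\circ=M\setminus\Sigma$ the flow is generated by a $C^\infty$
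vector field $X$.
\item[(b)] Each orbit $\gamma\subset\Sigma$ passes through the vertex of a
pronged section, whose charts are smooth and transverse to $X$ away from the
vertex. The first return map permutes the stable prongs and the unstable prongs.
In the charts of the half-discs it is a local $C^\infty$ diffeomorphism and the
return time is $C^\infty$. The first iterate which fixes all prongs has
derivative $\diag(e^{\alpha_\gamma T_\gamma},e^{-\beta_\gamma T_\gamma})$ at $0$,
where $T_\gamma$ is its return time at $0$ and $\alpha_\gamma,\beta_\gamma>0$.
\item[(c)] There is a continuous invariant splitting
$TM^\circ/\R X=E^u\oplus E^s$ into line bundles, which are contracted at a uniform
exponential rate in negative and positive time respectively. Lengths are measured
in a metric on $M^\circ$ which, near $\Sigma$, is uniformly equivalent to the
Euclidean metric in flow boxes over the half-discs.
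\end{itemize}
\end{definition}

\subsection{Blow-up}
Let $\widetilde{\R^2}=[0,\infty)\times S^1$ be the plane in polar coordinates. A
local diffeomorphism $F$ fixing $0$ lifts smoothly to $\widetilde{\R^2}$, and
$|F(z)|/|z|$ is smooth and positive there. So polar coordinates in the flow boxes
over half-discs define a compact smooth manifold with boundary $\wM$, with
interior $M^\circ$, to which $\varphi$ lifts smoothly. The functions
$\rho\circ\varphi_t/\rho$ and the Jacobians of $\varphi_t$ with respect to $\nu$
are smooth and positive on $\wM$. In particular, the norm of composition with
$\varphi_t$ on $L^2(\nu)$ grows at most exponentially.

Given $\tilde f,\tilde g\in C^\infty(\wM)$, put $f=\rho^b\tilde f$,
$g=\rho^a\tilde g$ and $\hC(s,a,b)=\hC_{f,g}(s)$. Let
\[
\Omega=\{(s,a,b)\in\C^3:\ \re a>-1,\ \re b>-1\}.
\]
There is $\sigma_0>0$ such that $\hC$ is holomorphic on
$\Omega\cap\{\re s>\sigma_0\}$.

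We write $\cS^r_a$ for the space of functions $|z|^a\tilde u$ supported in the
unit disc, with $\tilde u\in C^r(\widetilde{\R^2})$. A family in $\cS^r_a$ is
called holomorphic or meromorphic if the family $\tilde u$ is. Whenever a family
of functions has to be extended across a boundary, we use Seeley's extension
operator \cite{Se}, which is linear and bounded on every $C^r$.

\subsection{Meromorphic families}\label{sec:mero}
A function on a convex domain in $\C^n$, with values in a Banach space, has
\emph{poles on a family of hyperplanes} if locally it becomes holomorphic after
multiplication by a finite product of their equations. The order of the pole is
constant along each hyperplane, outside a proper analytic subset. So a hyperplane
can be deleted from the family as soon as the function is holomorphic near one of
its points. We call the hyperplanes which cannot be deleted \emph{polar}.

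We use the analytic Fredholm theorem in the following form. Let $L_\zeta$ be a
holomorphic family of operators on a Hilbert space, all of essential norm less
than $1$, and suppose that $1-L_\zeta$ is injective for some $\zeta$. Then locally
there is a scalar holomorphic function $d\not\equiv0$, vanishing exactly where
$1-L_\zeta$ is not injective, such that $d(\zeta)(1-L_\zeta)^{-1}$ is
holomorphic. If $\zeta$ is a single variable, the polar parts have finite rank.

\section{Hyperbolic transfer operators}\label{sec:operators}
Here we introduce the function spaces and prove three lemmas about weighted
composition operators. The results are of a standard kind
(cf.\ \cite{BT,FRS,DG}). Functions supported in the unit disc are regarded as
functions on the torus $(\R/2\pi\Z)^2$.

\subsection{The spaces $\cH_N$ and $\cG_N$}
Consider the open cones
\[
\mathcal C^u=\{|\xi_2|<|\xi_1|/2\},\qquad \mathcal C^s=\{|\xi_1|<|\xi_2|/2\}.
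\]
Fix a smooth even function $\mathfrak p:\R^2\to[0,1]$, homogeneous of degree $0$
for $|\xi|\geq1$, which vanishes on $\mathcal C^u$ and equals $1$ on
$\{|\xi_2|\geq|\xi_1|,\ |\xi|\geq1\}$. Let $\Pi$ be the Fourier multiplier with
symbol $\mathfrak p$. For an integer $N\geq2$ let $\cH_N$ be the Hilbert space of
distributions with norm
\[
\|u\|_{\cH_N}^2=\|u\|_{H^{-N}}^2+\|\Pi u\|_{H^N}^2.
\]
It is a weighted $\ell^2$ space of Fourier coefficients, so smooth functions are
dense in it. Since $|\xi|\leq3|\xi_2|$ on $\supp\mathfrak p$,
\begin{equation}\label{eq:embed}
\|u\|_{\cH_N}\leq C_N\sum_{l\leq N}\|\partial_y^lu\|_{L^2}.
\end{equation}
In particular, $\cH_N$ contains the $C^N$ functions and their products with
$\mathbf 1_{x>0}$.

Let $\cG_N$ be the space obtained from $\cH_N$ by exchanging $x$ and $y$. The
product of the two Fourier weights is at least $1$. Hence the pairing
$\langle v,u\rangle=\int vu\,dx\,dy$ is bounded on $\cG_N\times\cH_N$.

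\subsection{Essential norms}
An invertible matrix $P$ is \emph{admissible} if every $\xi\neq0$ satisfies
$\xi\in\mathcal C^s$ or $P\xi\in\mathcal C^u$. It is \emph{hyperbolic} if, in
addition, for $\xi\neq0$,
\[
\xi\notin\mathcal C^s\ \Rightarrow\ |P\xi|>2|\xi|,\qquad
P\xi\notin\mathcal C^u\ \Rightarrow\ |P\xi|<|\xi|/2.
\]
Both conditions are open, and $\diag(\lambda,\mu)$ is hyperbolic if
$\lambda\geq5$ and $0<\mu\leq1/5$. A diffeomorphism $\kappa$ between open subsets
of the unit disc is called admissible or hyperbolic on a set if the transpose
$D\kappa(z)^t$ is so at each point of the set.

\begin{lemma}\label{lem:ess}
Let $Lu=w\cdot u\circ\kappa$ with $w\in C_c^\infty$. If $\kappa$ is admissible on
$\supp w$, then $L$ is bounded on $\cH_N$. If $\kappa$ is hyperbolic on $\supp w$,
then the essential norm of $L$ is at most
$c_N=2^{-N}\sup|w|\,|\det D\kappa|^{-1/2}$.
\end{lemma}

\begin{proof}
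Let $Q_1,Q_2$ be classical Fourier multipliers with principal symbols $q_1,q_2$.
The change of variables theorem for pseudodifferential operators
\cite[\S18.1]{Ho} gives two facts. First, if the orders add up to zero, then
$Q_1LQ_2$ is bounded on $L^2$, with essential norm at most
\[
\sup_{z,\,\xi\neq0}|w(z)|\,|\det D\kappa(z)|^{-1/2}\,
|q_1(D\kappa(z)^t\xi)\,q_2(\xi)|.
\]
Second, if for $z\in\supp w$ the matrices $D\kappa(z)^t$ map the conic support of
$Q_2$ outside that of $Q_1$, then $Q_1LQ_2$ is smoothing.

Put $Q=(1-\Delta)^{N/2}$. We have
\begin{align*}
Q\Pi Lu&=(Q\Pi LQ^{-1})\,Q\Pi u+Q\Pi L(1-\Pi)u,\\
Q^{-1}Lu&=(Q^{-1}L(1-\Pi)Q)\,Q^{-1}u+Q^{-1}L\Pi u.
\end{align*}
By admissibility $\Pi L(1-\Pi)$ is smoothing, and $\Pi$ maps $\cH_N$ into $H^N$.
So the last term in each line is a compact operator $\cH_N\to L^2$. The two
operators in parentheses are bounded on $L^2$, and in the hyperbolic case their
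essential norms are at most $c_N$. Thus $L$ is bounded, and in that case
$\limsup\|Lu_n\|_{\cH_N}\leq c_N$ for every weakly null sequence of unit vectors.
\end{proof}

The norm of $L$ is controlled by finitely many derivatives of $w$. So holomorphic
families of weights give holomorphic families of operators.

\begin{lemma}\label{lem:neumann}
Let $L$ be a square matrix whose entries are finite sums of operators as in
Lemma~\ref{lem:ess}. If its essential norm on $\cH_N$ and its norm on $L^\infty$
are less than $1$, then its spectral radius on $\cH_N$ is less than $1$.
\end{lemma}

\begin{proof}
The family $(1-\zeta L)^{-1}$ is meromorphic near the closed unit disc. For smooth
$u,v$ its matrix element $\sum_n\zeta^n\langle v,L^nu\rangle$ is holomorphic there.
Since smooth functions are dense in $\cH_N$ and separate its points, there is no
pole.
\end{proof}

In this situation, for $u\in\cH_N\cap L^\infty$ the series $\sum L^nu$ converges
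in both spaces, to the same distribution.

\subsection{A single fixed point}

\begin{lemma}\label{lem:fixed}
Let $\Phi=(xq_1,yq_2)$ be hyperbolic on $\supp w\ni0$, with $q_1\geq2$ and
$0<q_2\leq1/2$ there, and let $2^{N-1}>\sup|w|$. If $u=w\cdot u\circ\Phi$ for some
non-zero $u\in\cH_N$, then $w(0)\,q_1(0)^{-k-1}q_2(0)^l=1$ for some
$k,l\in\Z_{\geq0}$.
\end{lemma}

\begin{proof}
The support of $u$ lies in $\supp w$ and is mapped into itself by $\Phi$, so it
lies in $\{x=0\}$. Hence $u=\sum_{j\leq k}\delta^{(j)}(x)u_j(y)$ with $u_k\neq0$.
Its Fourier coefficients are proportional to
$\sum_j(i\xi_1)^j\widehat u_j(\xi_2)$. Taking $\xi_1=0,\dots,k$ and inverting a
Vandermonde matrix, we get $u_j\in H^N\subset C^{N-1}$. Comparing coefficients of
$\delta^{(k)}$ gives
\[
u_k(y)=w(0,y)\,q_1(0,y)^{-k-1}\,u_k\big(yq_2(0,y)\big).
\]
If $u_k$ vanishes at $0$ to exact order $l\leq N-2$, the claim follows. Otherwise
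$c=\sup|u_k(y)|/|y|^{N-1}$ is finite and satisfies $c\leq2^{1-N}\sup|w|\cdot c$.
This forces $u_k=0$, a contradiction.
\end{proof}

\section{Sections cut along the unstable prongs}\label{sec:sections}
In this section we express $\hC$ through a transfer operator with finitely many
smooth branches, and deduce the first part of Theorem~\ref{thm:main}.

\subsection{Sections and branches}
Fix a large integer $q$. For a singular orbit $\gamma$ put $T=qT_\gamma$. Let
$F=\varphi_\tau$ be the return map to its pronged section with $\tau(o)=T$. We
choose $q$ so that, for every $\gamma$,
\[
\lambda:=e^{\alpha_\gamma T}\geq5,\qquad \mu:=e^{-\beta_\gamma T}\leq1/5.
\]
This meaning of $\lambda$ is kept until the end of \S\ref{sec:proof}. We use only
the half-discs bounded by unstable prongs, with charts in $\{y\geq0\}$. In such a
chart $F$ preserves both axes, so
\begin{equation}\label{eq:F}
F(x,y)=(xf_1,yf_2),\qquad f_1(0)=\lambda,\quad f_2(0)=\mu,
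\end{equation}
with smooth $f_1,f_2$. We extend $f_1$, $f_2$ and $\tau$ smoothly to a full
neighbourhood of $0$.

\begin{lemma}\label{lem:sections}
There are finitely many sections $K_1,\dots,K_d$, each identified by a chart with
a subset of the unit disc, with the following properties.
\begin{itemize}
\item[(a)] Each $K_j$ is either a closed transverse disc in $M^\circ$ (a regular
section), or a set $\{|z|\leq r,\ y\geq0\}$ in one of the above half-discs (a
singular section). Each such half-disc is used once.
\item[(b)] Away from the vertices, $E^u$ and $E^s$ make angles less than $1/10$
with the $x$-axis and the $y$-axis respectively.
\item[(c)] Every orbit in $M^\circ$ meets $\Int K$ at arbitrarily large times,
where $K=\bigsqcup K_j$ and interiors are taken in $\R^2$.
\end{itemize}
\end{lemma}

\begin{proof}
In a half-disc, a vector $v\in E^s(z)$ satisfies $|DF^n(z)v|\leq C|v|$ as long as
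the iterates stay near $0$, with $C$ independent of $n$. Letting $z\to0$ and then
$n\to\infty$, we see that $E^s(z)$ tends to the $y$-axis. In the same way $E^u(z)$
tends to the $x$-axis. So (b) holds on the singular sections if $r$ is small.

Let $D_\gamma$ be the interior, in the pronged section of $\gamma$, of the union
of its singular sections. The set $O$ of points whose positive orbit meets some
$D_\gamma$ is open and contains $\Sigma$. On each unstable prong choose a compact
segment not containing the vertex, which is reached under iteration of $F$ by all
non-vertex points of that prong in $D_\gamma$. These segments and $M\setminus O$
form a compact subset of $M^\circ$. So there are finitely many small transverse
discs, with charts satisfying (b), whose interiors meet the positive orbit of each
of its points. Now every positive orbit in $M^\circ$ meets $\Int K$. As $M^\circ$
is invariant, (c) follows.
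\end{proof}

The sections may overlap in $M$. We regard them as lying in $d$ separate planes,
and write $\cH_N$ and $\cG_N$ also for the direct sums of $d$ copies.

\begin{lemma}\label{lem:branches}
There are finitely many branches $(\theta_e,\kappa_e,\tau_e)$, each leading from
one of these planes to another or to itself, such that:
\begin{itemize}
\item[(a)] $\theta_e\in C_c^\infty$, $\theta_e\geq0$, and $\sum_e\theta_e\leq1$
with equality on $K$;
\item[(b)] on $\supp\theta_e$ the map $\kappa_e$ is hyperbolic and the function
$\tau_e$ is smooth and positive;
\item[(c)] $\kappa_e(z)=\varphi_{\tau_e(z)}(z)\in K$ for
$z\in K\cap\supp\theta_e$;
\item[(d)] each singular section has a central branch $(\theta,F,\tau)$, where
$\theta$ is any prescribed cutoff with small support which equals $1$ near the
vertex;
\item[(e)] for every other branch, $\supp\theta_e$ contains no vertex and
$\kappa_e(\supp\theta_e)\subset\Int K$.
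\end{itemize}
\end{lemma}

\begin{proof}
The central branches satisfy (b) and (c), because $F$ preserves $\{y\geq0\}$. Let
$z\in K$ be different from the vertices. Choose a large $t$ with
$\varphi_t(z)\in\Int K$, and let $\kappa$ be the holonomy along this orbit segment.
If $z$ lies on an unstable prong, extend $\kappa$ and its flight time smoothly
across the prong.

The derivative $D\kappa(z)$ expands $E^u$ and contracts $E^s$ as strongly as we
wish. Let $P$ be its transpose, and use Lemma~\ref{lem:sections}(b) at both ends.
A unit covector $\xi\notin\mathcal C^s$ is bounded away from zero on $E^u$. Hence
$P\xi$ is long and close in direction to the annihilator of $E^s$, so it lies in
$\mathcal C^u$. If $P\xi\notin\mathcal C^u$, then $|P\xi|$ is comparable to the
norm of its restriction to $E^s$, which is small. So $\kappa$ is hyperbolic near
$z$.

Cover the compact set $K\cap\supp(1-\theta)$ by finitely many such neighbourhoods,
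where $\theta=0$ on regular sections. Multiplying a subordinate partition of unity
by $1-\theta$ gives the remaining $\theta_e$.
\end{proof}

Define
\[
\cL_su=\sum_e\theta_e\,e^{-s\tau_e}\,u\circ\kappa_e=\cM_su+\cE_su,
\]
where $\cM_s$ collects the central branches. Given $R$, Lemma~\ref{lem:ess} shows
that for all large $N$ the essential norm of $\cL_s$ is less than $1$ for $|s|<R$.
For $\re s>0$ its norm on $L^\infty$ is less than $1$. By Lemma~\ref{lem:neumann}
and \S\ref{sec:mero},
\begin{equation}\label{eq:resolvent}
(1-\cL_s)^{-1}:\cH_N\to\cH_N\ \text{ is meromorphic for }|s|<R,
\end{equation}
with polar parts of finite rank.

\subsection{Reduction of correlations to the sections}

\begin{proposition}\label{prop:reduction}
For $\re s,\re a,\re b>0$ we have
\begin{equation}\label{eq:reduction}
\hC(s,a,b)=E+\langle B,U\rangle,\qquad U=\sum_{n\geq0}\cL_s^nA.
\end{equation}
Here $E$ is holomorphic on $\Omega$, $A$ is entire in $(s,a)$ and $B$ is entire in
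$(s,b)$. In the planes of regular sections $A$ and $B$ are smooth. In the planes
of singular sections $A\in\cS^\infty_a$ and $B\in\mathbf 1_{y>0}\,\cS^\infty_b$.
On $K$ we have $U=\int_0^\infty e^{-st}g\circ\varphi_t\,dt$.
\end{proposition}

\begin{proof}
The bounded function $G=\int_0^\infty e^{-st}g\circ\varphi_t\,dt$ satisfies
\begin{equation}\label{eq:G}
G(z)=\int_0^te^{-st'}g(\varphi_{t'}z)\,dt'+e^{-st}G(\varphi_tz).
\end{equation}
So $G=A+\cL_sG$ on $K$, where
\[
A(z)=\sum_e\theta_e(z)\int_0^{\tau_e(z)}e^{-st}g(\varphi_tz)\,dt.
\]
In a singular plane this defines $A$ on $\{y\geq0\}$. There $|z|^{-a}A$ is smooth
in polar coordinates, since the flow lifts to $\wM$. We extend it to the whole
plane in the angular variable. By Lemma~\ref{lem:branches}(c) the identity
$G=A+\cL_sG$ can be iterated on $K$, and so $G=U$ on $K$.

Cover $M$ by finitely many flow boxes $\{\varphi_{-t}(z):z\in D,\ t\in I\}$, where
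$D$ is relatively compact in $\Int K$ or is one of the $D_\gamma$. Split $f$ with a
subordinate partition of unity on $\wM$. For a piece $f_0$ write
$d\nu=J\,dz\,dt$ in its flow box and apply \eqref{eq:G} at $\varphi_{-t}(z)$. The
first term contributes an integral over a bounded range of times, which is
holomorphic on $\Omega$. The second contributes
\[
\int_DG(z)\Big(\int_Ie^{-st}f_0(\varphi_{-t}z)J(z,t)\,dt\Big)dz.
\]
If $D=D_\gamma$, we split this integral among the singular sections, where $J$ is
smooth in polar coordinates. Summing over the pieces gives $E$ and $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The functions $A$ and $B$ depend only on $s$ and, linearly, on $g$ and $f$
respectively. Put $\|g\|_N=\|\rho^{-N}g\|_{C^N(\wM)}$. Elements of $\cS^N_N$ have
bounded derivatives up to order $N$. So \eqref{eq:embed} gives, for $|s|<R$,
\[
\|A\|_{\cH_N}\leq C\|g\|_N,\qquad \|B\|_{\cG_N}\leq C\|f\|_N.
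\]
The jump of $B$ across $\{y=0\}$ is harmless, as $\cG_N$ requires only derivatives
in $x$. If these norms are finite, then
\begin{equation}\label{eq:regular}
\hC_{f,g}(s)=E+\langle B,(1-\cL_s)^{-1}A\rangle,
\end{equation}
and \eqref{eq:resolvent} proves all the assertions in $|s|<R$. The radius $R$ is
arbitrary.
\end{proof}

Formula \eqref{eq:regular} also shows that, at every point of $\{|s|<R\}$, the
Laurent coefficients of $\hC_{f,g}$ are continuous in $f$ and $g$ for the norm
$\|\cdot\|_N$.

\section{Correction of observables near a singular orbit}\label{sec:correction}
This section is local. We solve a cohomological equation near the unstable
directions of the blown-up plane, and use the solution to move the singularity of
an observable to the stable directions.

\subsection{A local cohomological equation}
The following lemma uses Sternberg's splitting of a highly flat function into a
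forward and a backward part \cite{St}.

\begin{lemma}\label{lem:cohom}
Let $\Phi(x,v)=(xq_1,vq_2)$ be smooth near $0$, with $q_1(0)>1>q_2(0)>0$. Let
$w_\zeta$ and $Y_\zeta$ be entire families of smooth functions near $0$, where
$w_\zeta$ has no zeros and $w_\zeta(0)$ is not constant. Fix $r$ and let $\zeta$
range over a bounded ball. Then, in a fixed neighbourhood of $0$, the equation
\[
h-w_\zeta\cdot h\circ\Phi=Y_\zeta
\]
has a $C^r$ solution which is meromorphic in $\zeta$. Its poles lie in finitely
many of the sets $\{w_\zeta(0)q_1(0)^kq_2(0)^l=1\}$, $k,l\geq0$.
\end{lemma}

\begin{proof}
Let $n$ be large. On Taylor polynomials of degree less than $2n$ the left side is
triangular, with diagonal entries $1-w_\zeta(0)q_1(0)^kq_2(0)^l$. After solving
this finite system, we may assume that $Y_\zeta$ vanishes to order $2n$. Taylor's
formula then gives $Y_\zeta=x^nY_1+v^nY_2$, with smooth $Y_1,Y_2$ depending
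linearly on $Y_\zeta$.

Write $\Phi^{-1}=(xq_1',vq_2')$. Choose a cutoff $\chi$, equal to $1$ near $0$, on
whose support $0<q_2,q_1'\leq c<1$. The operators
\[
\mathcal N_+u=\chi\,w_\zeta\,q_2^n\cdot u\circ\Phi,\qquad
\mathcal N_-u=\chi\,(q_1')^n\cdot(u/w_\zeta)\circ\Phi^{-1}
\]
have norms $O(n^rc^n)$ on $C^r$, uniformly in $\zeta$. Take $n$ so that these
norms are less than $1/2$. Then
\[
h=v^n\sum_{j\geq0}\mathcal N_+^j(\chi Y_2)-x^n\sum_{j\geq1}\mathcal N_-^j(\chi Y_1)
\]
solves the equation wherever $\chi=\chi\circ\Phi=1$.
\end{proof}

\subsection{The correction}
Let $F$ be as in \eqref{eq:F}, let $J$ and $\tau$ be smooth and positive with
$\tau(0)=T$, and consider
\[
\cM_su=\theta\,J\,e^{-s\tau}\,u\circ F.
\]
The weight $J$ is included so that the result also applies to the transpose of a
central branch. We increase $\sigma_0$ so that $Je^{-\sigma_0\tau}<1$ on
$\supp\theta$. In the coordinates $(x,v)=(x,y/x)$ and $(u,y)=(x/y,y)$, the map $F$
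becomes
\[
F^+(x,v)=(xf_1,\,vf_2/f_1),\qquad F^-(u,y)=(uf_1/f_2,\,yf_2).
\]
Both maps are smooth near $0$, and $DF^-(0)=\diag(\lambda/\mu,\mu)$. Fix
$\epsilon<1/20$ so small that $F^-$ is hyperbolic on $\{|u|,|y|\leq2\epsilon\}$
and that $f_1>2$, $0<f_2<1/2$ on $\{|z|\leq3\epsilon\}$. We assume that
$\supp\theta\subset\{|z|<\epsilon\}$, and put
$\mathcal V=\{|x|\leq\epsilon|y|,\ |z|<\epsilon\}$.

\begin{proposition}\label{prop:correction}
Let $\iota=1$ or $\iota=\mathbf 1_{x>0}$, and let $A\in\iota\,\cS^\infty_a$ be
entire in $(s,a)$. Let $R>\sigma_0$ and let $N$ be large. For $|s|,|a|<R$ there is
a decomposition
\[
A=(1-\cM_s)h+A'+A''
\]
with the following properties.
\begin{itemize}
\item[(a)] The functions $h,A',A''$ are meromorphic in $\iota\,\cS^N_a$, with
poles on hyperplanes of the form $sT-a\log\lambda=\mathrm{const}$. Moreover $A'$
is supported in $\mathcal V$, and $A''$ vanishes on a fixed neighbourhood of $0$.
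\item[(b)] The series $V=\sum_{n\geq0}\cM_s^nA'$, which converges uniformly for
$\re s>\sigma_0$ and $\re a>0$, is supported in $\mathcal V$. For every smooth
$\psi$ vanishing near $0$, the function $\psi V$ continues meromorphically with
values in $\cH_N$. Its poles lie on the hyperplanes in (a) and on those given by
\begin{equation}\label{eq:localpoles}
e^{sT}=J(0)\,\mu^{a+l}(\mu/\lambda)^{k+1},\qquad k,l\in\Z_{\geq0}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(a) Multiplication by $\iota$ commutes with $\cM_s$, so we may take $\iota=1$.
Near the direction of the positive $x$-axis write $A=x^aY(x,v)$, and extend $Y$
smoothly to $x<0$. For $h=x^a\tilde h(x,v)$ the equation $(1-\cM_s)h=A$ reads,
near $(x,v)=0$,
\[
\tilde h-Je^{-s\tau}f_1^a\cdot\tilde h\circ F^+=Y.
\]
Lemma~\ref{lem:cohom} gives a $C^N$ solution, with poles of the stated form. The
negative $x$-axis is treated in the same way. Cutting off the two solutions gives
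$h_0\in\cS^N_a$ such that $A_0=A-(1-\cM_s)h_0$ vanishes near these two boundary
points of $\widetilde{\R^2}$. So, near the origin, $A_0$ is supported in a fixed
cone $\{|x|\leq C|y|\}$.

The operator $\cM_s$ preserves $\cS^N_a$ and divides the opening $C$ by at least
$4$. Hence, for a fixed $n_0$, the function $\cM_s^{n_0}A_0$ is supported in
$\mathcal V$ near the origin. For a cutoff $\chi$ with small support, equal to $1$
near $0$, we can therefore take
\[
h=h_0+\sum_{n<n_0}\cM_s^nA_0,\qquad A'=\chi\,\cM_s^{n_0}A_0,\qquad
A''=(1-\chi)\,\cM_s^{n_0}A_0.
\]

(b) Since $\cM_s$ preserves the property of being supported in $\mathcal V$, the
first claim holds. The two halves of $\mathcal V$ do not interact, and we treat
$y>0$. Write $A'=y^aY'(u,y)$ there. The function $Y'$ is $C^N$, possibly
multiplied by $\mathbf 1_{u>0}$. After extension to $y<0$ it belongs to $\cH_N$,
by \eqref{eq:embed}.

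Let $\chi_0\in C_c^\infty(-2\epsilon,2\epsilon)$ be a cutoff equal to $1$ on
$[-\epsilon,\epsilon]$, and put
\[
\widetilde{\cM}_{s,a}W=\chi_0(u)\,\theta Je^{-s\tau}f_2^a\cdot W\circ F^-,
\]
where $\theta,J,\tau,f_2$ are evaluated at $(uy,y)$. On $\{y>0\}$ we have
$V=y^a\widetilde V(x/y,y)$ with
$\widetilde V=\sum_n\widetilde{\cM}_{s,a}^nY'$. The weight of
$\widetilde{\cM}_{s,a}$ is smooth and entire in $(s,a)$, so for large $N$ its
essential norm is less than $1$ when $|s|,|a|<R$. By Lemma~\ref{lem:fixed},
$1-\widetilde{\cM}_{s,a}$ is injective unless \eqref{eq:localpoles} holds. By
Lemma~\ref{lem:neumann} and \S\ref{sec:mero},
$\widetilde V=(1-\widetilde{\cM}_{s,a})^{-1}Y'$ continues meromorphically in
$\cH_N$ with the stated poles.

It remains to return to the original coordinates. We have
\[
\mathbf 1_{y>0}\psi V=w\cdot\widetilde V\circ\kappa,\qquad
w=\mathbf 1_{y>0}\,\psi\,\chi_0(x/y)\chi_0(y)\,y^a,\qquad\kappa(x,y)=(x/y,y).
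\]
The weight $w$ is smooth because $\psi$ vanishes near $0$. Moreover
\[
D\kappa^t\xi=(\xi_1/y,\ \xi_2-u\xi_1/y).
\]
If $\xi\notin\mathcal C^s$, the ratio of the second component to the first is at
most $2|y|+|u|\leq6\epsilon<1/2$ in absolute value. So $\kappa$ is admissible on
$\supp w$, and Lemma~\ref{lem:ess} completes the proof.
\end{proof}

\section{Meromorphic continuation for singular observables}\label{sec:proof}
We now combine the correction with the global transfer operator, and then discard
the artificial poles.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The argument has four parts. In the first three we fix $R>\sigma_0$, take $N$
large, and assume $|s|,|a|,|b|<R$. Identities are first derived for
$\re s>\sigma_0$ and $\re a,\re b>0$, away from the poles of the corrections.
There all functions are bounded and all series converge uniformly.

\medskip
\emph{Part I: Correction of both observables.}
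In each singular plane, apply Proposition~\ref{prop:correction} to the function
$A$ of \eqref{eq:reduction}, with $J=1$ and $\iota=1$. The transpose of the
central branch is
\[
\cM_s^tv=|\det DF^{-1}|\cdot(\theta e^{-s\tau}v)\circ F^{-1}.
\]
After exchanging $x$ and $y$ it has the form considered in
\S\ref{sec:correction}, with $(\lambda,\mu)$ replaced by $(1/\mu,1/\lambda)$ and
$J(0)=1/(\lambda\mu)$. We choose $\supp\theta$ small enough for both operators.
Then the proposition also applies to $B$, and we obtain
\begin{align*}
A&=(1-\cM_s)h+A'+A'',& V&=\textstyle\sum_n\cM_s^nA',\\
B&=(1-\cM_s^t)h^*+B'+B'',& V^*&=\textstyle\sum_n(\cM_s^t)^nB'.
\end{align*}
In the regular planes put $A''=A$, $B''=B$, and let the other terms be zero. The
function $V$ is supported in $\{|x|\leq\epsilon|y|\}$ and $B'$ in
$\{|y|\leq\epsilon|x|\}$, so
\begin{equation}\label{eq:disjoint}
\langle B',V\rangle=0.
\end{equation}

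Choose a smooth $\psi$ which vanishes near the vertices and equals $1$ outside a
very small neighbourhood of them. Then $A''=\psi A''$, $B''=\psi B''$ and, by
Lemma~\ref{lem:branches}(e), $\cE_s=\psi\cE_s\psi$. The functions
$A'',\psi h,\psi V$ are meromorphic in $\cH_N$, and $B'',\psi h^*,\psi V^*$ are
meromorphic in $\cG_N$.

\medskip
\emph{Part II: The regular remainder.}
Put $U_0=U-h-V$. Since $(1-\cL_s)U=A$ and $(1-\cM_s)(h+V)=A-A''$, we have
\[
U_0=(1-\cL_s)^{-1}\big(A''+\cE_s\psi(h+V)\big).
\]
By \eqref{eq:resolvent}, $U_0$ is meromorphic in $\cH_N$. The same then holds for
\begin{equation}\label{eq:EU}
\cE_sU=\cE_s\psi(h+V)+\cE_sU_0
\quad\text{and}\quad Z:=(1-\cM_s)U_0=A''+\cE_sU.
\end{equation}
Note that $Z=\psi Z$.

\medskip
\emph{Part III: Continuation in three variables.}
By \eqref{eq:disjoint} and $(1-\cM_s)V=A'$,
\[
\langle B,V\rangle=\langle h^*,A'\rangle+\langle B'',\psi V\rangle.
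\]
Since $B=(1-\cM_s^t)(h^*+V^*)+B''$,
\[
\langle B,U_0\rangle=\langle\psi(h^*+V^*),Z\rangle+\langle B'',U_0\rangle.
\]
Together with \eqref{eq:reduction} this gives
\[
\hC=E+\langle B,h\rangle+\langle h^*,A'\rangle
+\langle B'',\psi V+U_0\rangle+\langle\psi(h^*+V^*),Z\rangle.
\]
The second and third terms are integrals of $|z|^{a+b}$ times bounded functions,
and they converge for $\re(a+b)>-2$. The last two terms are pairings of $\cG_N$
with $\cH_N$. As $R$ is arbitrary, $\hC$ is meromorphic on $\Omega$, with poles on
hyperplanes of three types:
\begin{itemize}
\item[(1)] $s=\mathrm{const}$;
\item[(2)] $s-\alpha_\gamma a=\mathrm{const}$ or
$s-\beta_\gamma b=\mathrm{const}$;
\item[(3)] the components of $e^{sT}=\mu^{a+l}(\mu/\lambda)^{k+1}$ and of
$e^{sT}=\lambda^{-b-l-2}(\mu/\lambda)^k$.
\end{itemize}
The two equations in (3) are \eqref{eq:localpoles} for $\cM_s$ and for $\cM_s^t$.

\medskip
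\emph{Part IV: Removal of artificial poles.}
A hyperplane of type (2) contains points of $\Omega$ with $\re s>\sigma_0$, where
$\hC$ is holomorphic. So it is not polar.

Let $s_*\notin\Res(\varphi)$, and choose $N$ so that \eqref{eq:regular} is valid
in a disc containing $s_*$. If $\re a,\re b>2N$, then $f$ and $g$ are limits in the
norm $\|\cdot\|_N$ of functions in $C_c^\infty(M^\circ)$, obtained by cutting off
near $\rho=0$. By continuity of Laurent coefficients, $\hC_{f,g}$ has no pole at
$s_*$. This holds for an open set of $(a,b)$, so $\{s=s_*\}$ is not polar.

Finally, the hyperplanes of type (3) are those defining $\Lambda^s_\gamma(a)$ and
$\Lambda^u_\gamma(b)$, except that $T_\gamma$ is replaced by $qT_\gamma$. The
construction works for every large prime $q$. So a polar hyperplane of this type
arises from the same orbit $\gamma$ for two different primes $q,q'$. As
$\frac1q\Z\cap\frac1{q'}\Z=\Z$, it belongs to the family defined with $T_\gamma$.
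Restricting to fixed $(a,b)$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
On the suspension consider $f\otimes\chi_1$ and $g\otimes\chi_2$, with
$\chi_1\in C_c^\infty(0,\frac12)$ and $\chi_2\in C_c^\infty(\frac12,1)$. We may
choose $\rho$ and $\nu$ of product form over their supports. The Laplace transform
of the correlation is
\begin{equation}\label{eq:suspension}
\Big(\int e^{st}\chi_1(t)\,dt\Big)\Big(\int e^{-st}\chi_2(t)\,dt\Big)
\sum_{n\geq0}e^{-sn}C_n(f,g).
\end{equation}
The first two factors can be made non-zero at any given $s$. So
$\sum_n\zeta^nC_n(f,g)$ is meromorphic on $\C$, and Cauchy's formula gives
\eqref{eq:expansion}, the $\omega$ being the reciprocals of its poles.

It remains to check that $e^s\in\cR_c(\phi)$ for $s\in\Res(\varphi)$. Finite sums
of product functions in flow boxes are dense in $C_c^\infty(M^\circ)$. By
continuity of Laurent coefficients, $s$ is a pole for a pair of such products. For
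that pair the Laplace transform differs from an expression of the form
\eqref{eq:suspension} by an entire function.
\end{proof}

\section{The full spectrum of a linear pseudo-Anosov map}\label{sec:linear}
In this section $\lambda$ is again the dilatation. We have $T_\gamma=1$ and
$\alpha_\gamma=\beta_\gamma=\log\lambda$, so the local resonances allowed by
Corollary~\ref{cor:maps} are
\begin{equation}\label{eq:allowed}
\lambda^{-2-a-l}\quad\text{and}\quad\lambda^{-2-b-l},\qquad l\in\Z_{\geq0}.
\end{equation}
Which of them occur is decided by integrals along horizontal lines passing near a
cone point. Integrals of this kind were analysed by Fr\k{a}czek and Kim
\cite[\S8]{FK} for surface flows with multiple saddles. We need the following
explicit case, where $z=x+iy$ and $\bar z^{\,c}=\overline{z^c}$ for real $c$.

\begin{lemma}\label{lem:beta}
Let $c,c'>0$ be non-integers, $a=c+c'$, and let $\Theta\in C_c^\infty(\R)$ equal
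$1$ near $0$. Up to a function smooth on $[0,\infty)$, the function
$y\mapsto\int\Theta(x)z^c\bar z^{\,c'}dx$ is a non-zero multiple of $y^{1+a}$ if
$a\notin\Z$, and of $y^{1+a}\log y$ if $a\in\Z$.
\end{lemma}

\begin{proof}
For $y>0$ and an integer $L\geq0$ with $L>a+1$,
\[
\int_\R\partial_y^L(z^c\bar z^{\,c'})\,dx
=(-1)^L\,2^{2+a}\pi\,e^{i\pi(c-c')/2}\,
\frac{\Gamma(L-1-a)}{\Gamma(-c)\Gamma(-c')}\,y^{1+a-L}.
\]
For $L=0$ and $a<-1$ this is Cauchy's beta integral. The general case follows by
differentiating in $y$ and continuing analytically in $(c,c')$. Under our
assumptions the constant is non-zero. The integral of
$(1-\Theta)\,\partial_y^L(z^c\bar z^{\,c'})$ is smooth up to $y=0$. Integrating
$L$ times in $y$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The proof has three parts.

\medskip
\emph{Part I: Decomposition of smooth functions.}
Near a cone point of angle $2\pi m$ take $\rho=|z|=|w|^m$, and let $\chi$ be a
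cutoff equal to $1$ near that point. By Borel's lemma, a smooth function of
$|w|\geq0$ and the angle can be written as $\sum_{k<m}|w|^k\tilde g_k$, with
$\tilde g_k$ smooth in $\rho$ and the angle. Fix $\varepsilon>0$. By Taylor's
formula, every element of $C^\infty(S)$ is then a finite linear combination of
functions of three kinds:
\begin{itemize}
\item[(a)] elements of $\cO_a$ with $a$ real and $\lambda^{-2-a}<\varepsilon$,
which include the smooth functions vanishing near the cone points;
\item[(b)] monomials $\chi w^j\bar w^{j'}$ with $m\nmid j$ and $m\nmid j'$;
\item[(c)] monomials $\chi w^j\bar w^{j'}$ with $m\mid j$ or $m\mid j'$.
\end{itemize}
The monomials lie in $\cO_{(j+j')/m}$. So \eqref{eq:expansion} follows from
Corollary~\ref{cor:maps}.

\medskip
\emph{Part II: All resonances lie in $\cR$.}
Let $\omega=e^{s_*}\notin\cR$ with $|\omega|\geq\varepsilon$. If $f$ and $g$ are
of kind (a) or (b), then $\omega$ does not occur, by \eqref{eq:allowed}.

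Let $\cP$ be the span of the functions of kind (c) and of the smooth functions
vanishing near the cone points. We write $\equiv$ for equality modulo the latter.
Modulo them, $\cP$ is spanned by the functions $\chi y^lz^c$ and their conjugates,
with $l\in\Z_{\geq0}$ and $c\in\frac1m\Z_{\geq0}$. The same is true with $x^l$ in
place of $y^l$. As $\partial_x(y^lz^{c+1})=(c+1)y^lz^c$, every $g\in\cP$ satisfies
$g\equiv\partial_xg_1$ with $g_1,\partial_yg_1\in\cP$. Similarly every $f\in\cP$
satisfies $f\equiv\partial_yf_1$ with $f_1,\partial_xf_1\in\cP$. For bounded
functions with integrable gradients, integration by parts gives
\begin{equation}\label{eq:parts}
\begin{aligned}
C_n(f,\partial_xg)&=-\lambda^{-n}C_n(\partial_xf,g),\\
C_n(\partial_yf,g)&=-\lambda^{-n}C_n(f,\partial_yg).
\end{aligned}
\end{equation}

Let $g\in\cP$, let $f=\rho^{b_0}\tilde f$ be of kind (a) or (b), and suppose that
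$\omega$ occurs. By \S\ref{sec:proof}, the function
$\sum_ne^{-sn}C_n(\rho^b\tilde f,g)$ is meromorphic in $(s,b)$. Its poles lie on
hyperplanes $s=\mathrm{const}$ and $e^s=\lambda^{-2-b-l}$. The point $(s_*,b_0)$
lies on none of the latter, so $\{s=s_*\}$ is polar. Thus $\omega$ occurs for the
pair $(\rho^b\tilde f,g)$ with arbitrarily large real $b$.

Choose $L$ with $\lambda^{-L}<\varepsilon$ and such a $b>L$. Write
$g=\partial_x^Lg_L+g_0$, where $g_L\in\cP$ is obtained by integrating $L$ times as
above and $g_0\equiv0$. By \eqref{eq:parts},
\[
C_n(\rho^b\tilde f,g)=C_n(\rho^b\tilde f,g_0)+O(\lambda^{-Ln}).
\]
On the right both functions are of kind (a), a contradiction. The case where
$f\in\cP$ and $g$ is of kind (a) or (b) is symmetric.

Finally let $f,g\in\cP$. By \eqref{eq:parts},
\[
C_n(\partial_yf_1,\partial_xg_1)=\lambda^{-2n}C_n(\partial_xf_1,\partial_yg_1),
\]
and the arguments on the right are again in $\cP$. The difference between
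$C_n(f,g)$ and the left side is covered by the previous cases. So if $\omega$
occurs for a pair in $\cP$, then $\lambda^2\omega$ occurs for the pair
$(\partial_xf_1,\partial_yg_1)$. These functions have zero mean and $\phi$ is
mixing, so $\lambda^2\omega\neq1$. Since $\cR\setminus\{1\}$ is stable under
multiplication by $\lambda^{-2}$, we get $\lambda^2\omega\notin\cR$. Repeating
this, we find resonances of modulus greater than $1$, which is impossible.

\medskip
\emph{Part III: All elements of $\cR$ occur.}
For $\cR_c(\phi)$ this holds by definition. Let $g$ be of kind (b) at a cone point
$\sigma$, and put $a=(j+j')/m_\sigma$ and $s_*=-(2+a)\log\lambda$. Suppose that
$e^{s_*}$ occurs in $C_n(f,g)$ for no smooth $f$ vanishing near the cone points.

Apply \S\ref{sec:sections} and \S\ref{sec:proof} to $g\otimes\chi_2$, with
$\chi_2\geq0$ non-zero. We choose all sections in the fibre $S$, with flat charts,
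and take $\theta(x,y)=\theta_0(x)\theta_0(y)$. On $K$ we have
\[
U=\Big(\int e^{-st}\chi_2(t)\,dt\Big)\sum_{n\geq0}e^{-sn}g\circ\phi^n.
\]
So, by assumption, $U$ is holomorphic at $s_*$ as a distribution on $\Int K$. By
Lemma~\ref{lem:branches}(e), $\cE_sU$ depends only on this restriction. It is
meromorphic in $\cH_N$ by \eqref{eq:EU}, hence holomorphic at $s_*$ in $\cH_N$.

Work in the plane of a singular section at $\sigma$ on which $y\geq0$. There
$F=\diag(\Lambda,\Lambda^{-1})$ with $\Lambda=\lambda^q$, $\tau=q$, and
\begin{equation}\label{eq:localU}
U=\sum_{n\geq0}\cM_s^n(A+\cE_sU).
\end{equation}
Take $\eta=\eta_1(x)\eta_2(y)\in C_c^\infty(\Int K)$, where $\eta_1=1$ near $0$
and $\eta_2\geq0$ is non-zero and supported at very small $y>0$. Put
$\Theta(x)=\prod_{k\geq1}\theta_0(\Lambda^{-k}x)$ and
$Y^\flat(y)=\int\Theta(x)Y(x,y)\,dx$. For all large $n$, a change of variables
gives
\begin{equation}\label{eq:test}
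\langle\eta,\cM_s^nY\rangle
=e^{-sqn}\Lambda^{-n}\int\eta_2(y)\,Y^\flat(\Lambda^{-n}y)\,dy.
\end{equation}

The map $Y\mapsto Y^\flat$ is bounded from $\cH_N$ to $H^N\subset C^{N-1}$. Indeed,
the frequencies with $|\xi_1|\leq|\xi_2|$ carry the weight $|\xi|^N$, and the
others are damped by the rapid decay of $\widehat\Theta$. If $Y^\flat$ is
$C^{N-1}$ on $[0,1]$ and $N>a+3$, Taylor's formula shows that the sum of
\eqref{eq:test} over $n$ continues meromorphically to a half-plane containing
$s_*$. Its poles are simple and satisfy $e^{sq}=\Lambda^{-1-l}$ with
$l\in\Z_{\geq0}$. So at $s_*$ it is holomorphic if $a\notin\Z$, and has at most a
simple pole if $a\in\Z$. This applies to $Y=\cE_sU$.

Near the vertex, on $\{y\geq0\}$,
\[
A=\Big(\int e^{-st}\chi_2(t)\,dt\Big)\sum_{k<q}e^{-sk}g\circ\phi^k.
\]
By Lemma~\ref{lem:beta}, $A^\flat$ is the sum of a smooth function and of
$c(s)y^{1+a}$, or $c(s)y^{1+a}\log y$ if $a\in\Z$. The $k$-th summand contributes
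to $c(s)$ in proportion to $e^{-sk}\lambda^{-k(2+a)}$, which equals $1$ at $s_*$.
Hence $c(s_*)\neq0$. Summed over $n$ in \eqref{eq:test}, this singular term has a
simple pole at $s_*$ if $a\notin\Z$, and a double pole if $a\in\Z$.

In both cases \eqref{eq:localU} shows that $\langle\eta,U\rangle$ has a pole at
$s_*$. This contradicts our assumption, so $\lambda^{-2-a}$ occurs.
\end{proof}

\end{document}
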